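\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dimh}{\dim_{\mathcal H}}
\allowdisplaybreaks

\begin{document}
\sloppy
\title[Hausdorff dimension of self-similar theta processes]{The Hausdorff dimension of self-similar theta processes, Riemann's function and quantum carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

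\begin{abstract}
Let $X$ be a continuous self-similar process with stationary increments which is proper and ergodic. We show that the Hausdorff dimensions of its range and graph are at least those of a Gaussian process with the same index, provided its law has a M\"obius or a Galilean symmetry. No density, independence or moment condition is needed. We apply this to the scaling limits of quadratic exponential sums. It follows that the graph of Riemann's function $\sum n^{-2}\sin(2\pi n^2t)$ has Hausdorff dimension $5/4$ and that the range of $\sum n^{-2}e^{2\pi in^2t}$ has Hausdorff dimension $4/3$. For the periodic Schr\"odinger equation with piecewise smooth data jumping at rational points, the graph of the density has Hausdorff dimension $3/2$ at almost every time, $7/4$ at almost every position and $11/4$ over space-time.
\end{abstract}

\maketitle

\section{Introduction}

Let $E\in\R^{d\times d}$ and $D\in\R^{m\times m}$ have eigenvalues with positive real parts. In the terminology of Li and Xiao \cite{LiXiao}, a random field $X:\R^d\to\R^m$ is $(E,D)$-operator-self-similar if $X(c^E\,\cdot)$ and $c^DX$ have the same law for each $c>0$. Let $\gamma_1\le\dots\le\gamma_m$ be the real parts of the eigenvalues of $D$ and $\gamma_{m+1}\le\dots\le\gamma_{m+d}$ those of $E$. Assume $\gamma_m<\gamma_{m+1}$ and put $s_j=\big(\operatorname{trace}E+\sum_{i\le j}(\gamma_j-\gamma_i)\big)/\gamma_j$. For proper Gaussian fields with stationary increments, S\"onmez \cite{Sonmez} proved that almost surely
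\begin{equation}\label{gauss}
\begin{aligned}
\dimh X([0,1]^d)&=\min\{m,s_1,\dots,s_m\},\\
\dimh\Gr X([0,1]^d)&=\min\{s_1,\dots,s_{m+d}\}.
\end{aligned}
\end{equation}
For $d=1$, $E=1$ and $D=HI$ these numbers are $\min\{m,1/H\}$ and $\min\{1/H,\,1+m(1-H)\}$.

Since \eqref{gauss} involves only the exponents, it is natural to ask for which other laws it holds. The upper bounds follow from moment estimates. The lower bounds rest on the boundedness of the density of $X(t)$, and so do their extensions to stable fields \cite{Sonmez2} and to general self-affine fields \cite{KS}. Some hypothesis is needed. If $B$ and $\beta$ are independent two-sided Brownian motions in $\R^3$ and $\R$, then $B\circ\beta$ is $\frac14$-self-similar with stationary increments, but its range has dimension $2$ rather than $3$.

Two classical deterministic problems lead to self-similar fields whose densities are difficult to control. Write $e(z)=e^{2\pi iz}$. The first problem concerns
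\begin{equation}\label{riemann}
R(t)=\sum_{n\ge1}\frac{e(n^2t)}{n^2},
\end{equation}
whose imaginary part is Riemann's function. Its self-similarity and pointwise regularity were described by Duistermaat \cite{Duis} and Jaffard \cite{Jaffard}, and it appears in the motion of polygonal vortex filaments \cite{HV}. Chamizo and C\'ordoba \cite{CC} showed that the graph of Riemann's function has box dimension $5/4$. Eceizabarrena \cite{Ece} showed that the Hausdorff dimension of the range of $R$, with a linear term added, lies between $1$ and $4/3$. Lai, Lau and Zhang \cite{LLZ} treated such series with independent random phases and left the deterministic case as their Conjecture 6.2.

The second problem is the Talbot effect. The solution of $2\pi i\,\partial_tu=\partial_x^2u$ on $\R/\Z$ with datum $u_0$ is
\begin{equation}\label{talbot}
u(t,x)=\sum_{n\in\Z}\widehat{u_0}(n)\,e(n^2t+nx).
\end{equation}
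For step data the graph of $|u|^2$ is known as a quantum carpet. Berry \cite{Berry} and Berry and Klein \cite{BK} predicted that its sections have dimension $3/2$ in space and $7/4$ in time. Oskolkov \cite{Osk} proved that the symmetric partial sums of \eqref{talbot} converge everywhere if $u_0$ has bounded variation. The value $3/2$ was confirmed for the upper box dimension by Rodnianski \cite{Rod} and, for $|u|^2$ and jumps at rational points, by Chousionis, Erdo\u gan and Tzirakis \cite{CET}. Bounds for the box dimension along other lines are given in \cite{ES}. To our knowledge, the Hausdorff dimension has not been determined in either problem. For the lacunary series of Weierstrass it is known; see \cite{Shen,RS} for integer bases and \cite{W1,W2} for recent work on real bases.

We prove the lower bounds in \eqref{gauss} for ergodic processes of arbitrary distribution that have one symmetry beyond scaling and translation (Theorem \ref{main}). From the method we deduce that
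\[
\dimh\Gr\im R([0,1])=\tfrac54,\qquad \dimh R([0,1])=\tfrac43
\]
(Theorem \ref{thmR}), and that Berry's values are Hausdorff dimensions when the jumps are at rational points (Theorem \ref{thmT}). The carpet itself then has dimension $11/4$, which is the value of \eqref{gauss} for $E=\operatorname{diag}(4,2)$ and $D=1$.

Our main tool is the flow which moves a point of the state space along the increments of the process. If its invariant functions do not depend on that point, the occupation measure has maximal entropy. Otherwise we show that the value of the process nearly determines a component of the value of every slightly deformed copy. Finitely many such copies determine the time, so again no entropy is lost.

Several ideas are borrowed. The periods of the invariant functions are Schmidt's essential values \cite{Schmidt}. Comparing nearby orbits on a Lusin set goes back to Ratner \cite{Ratner}. Lemma \ref{copies} is close in spirit to Wu's comparison of nearby projections \cite{Wu}, which is also used in \cite{W2}. Lemma \ref{lower} is a variant of the local entropy averages of Hochman and Shmerkin \cite{HS}. The use of the Jacobi group to build limit processes follows Cellarosi and Marklof \cite{CM}.

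Section 2 introduces the symmetries and constructs three processes from theta series. Section 3 contains the entropy argument. In Section 4 we state and prove the results on Hausdorff dimension. Estimates for exponential sums are collected in the Appendix.

\section{Invariance properties and theta representation}

Fix $0<H<1$. Let $\Omega_m$ be the Polish space of continuous $\omega:\R\to\R^m$ with $\omega(0)=0$, with a metric $\mathsf d$ for locally uniform convergence. For continuous $f$, $t\in\R$ and $r>0$ put
\[
Z_{t,r}f(s)=r^{-H}\big(f(t+rs)-f(t)\big).
\]
A random element $X$ of $\Omega_m$ is $H$-self-similar with stationary increments if and only if its law is invariant under all $Z_{t,r}$. If moreover each $Z_{0,r}$ with $r\ne1$ is ergodic, we call $X$ an \emph{$H$-process}. It is \emph{proper} if $\langle w,X(1)\rangle$ is not almost surely zero for any $w\neq0$.

For a proper $H$-process and $w\ne0$,
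\begin{equation}\label{nonconst}
\text{almost surely }\langle w,X\rangle\text{ is constant on no interval.}
\end{equation}
Indeed, the events $\{\langle w,X\rangle=0\text{ on }[-r,r]\}$ decrease in $r$ and have equal probability. Their intersection is scale invariant and hence null. Stationarity of the increments gives \eqref{nonconst}.

For continuous $f$ and a matrix function $\rho$ of class $C^1$ we define $\int\rho\,df$ by integration by parts. A \emph{symmetry} of $X$ is a pair of smooth functions $\rho:[0,1]\to\R^{m\times m}$ and $\psi:[0,1]\to\R$, with $\psi(0)=0$ and $\psi'>0$, such that
\begin{equation}\label{sym}
\Big\{\int_0^t\rho\,dX:t\in[0,1]\Big\}\stackrel{\rm d}=\big\{X(\psi(t)):t\in[0,1]\big\}.
\end{equation}
Its \emph{size} is $\sup(\|\rho-I\|+|\psi'-1|)$. We call $X$ \emph{M\"obius invariant} if
\[
\rho(t)=(1+at)^{-2H}I,\qquad \psi(t)=\psi_a(t):=\frac t{1+at}
\]
is a symmetry for every $a>0$. For Brownian motion this is a form of L\'evy's projective invariance. We call $X$ \emph{Galilean invariant} if $\R^m=\C^{m/2}$ and $\rho(t)=e(at+b)I$, $\psi(t)=t$ is a symmetry for all $a,b\in\R$.

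We now construct the examples. Let $G$ be the Jacobi group, the semidirect product of the metaplectic group $G_0$ and the Heisenberg group with compact centre. It acts continuously on the Schwartz space of $\R$ by the Schr\"odinger--Weil representation. It contains the scalars $e(b)$ and the operators
\begin{align*}
N(t,x)\varphi(y)&=e(ty^2+xy)\varphi(y),& A(\lambda)\varphi(y)&=\lambda^{1/2}\varphi(\lambda y),\\
B(a)\varphi(y)&=\varphi(y-a),& \widehat{V(a)\varphi}(\eta)&=e(-a\eta^2/4)\widehat\varphi(\eta),
\end{align*}
where $\lambda>0$. The $N(t,0)$ and $V(a)$ generate $G_0$. Together with the $N(0,x)$ and $B(a)$ they generate $G$.

Let $c:\Z\to\C$ be periodic and not identically zero, and put $\Theta(\varphi)=\sum_nc(n)\varphi(n)$. We use the classical transformation law of theta series with rational characteristics in the following form (see \cite{LV}, and \cite{CM} for $c\equiv1$): \emph{in each of the groups $G$ and $G_0$ there is a lattice $\Gamma$ such that $\Theta\circ\gamma=\Theta$ for all $\gamma\in\Gamma$.}

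For $H\in\{\frac14,\frac12,\frac34\}$ define kernels $\kappa_s=\kappa^H_s$ by
\[
\kappa^{1/4}_s(y)=y\,e(sy^2),\qquad \kappa^{1/2}_s(y)=e(sy),\qquad \kappa^{3/4}_s(y)=e(sy^2).
\]
When $H=\frac34$ we always take $c\equiv1$, replace $G$ by $G_0$, and set the parameters of $N(0,\cdot)$, $B(\cdot)$ and the scalar factor equal to zero. For $\chi\in C_c^\infty(\R)$ the integral $\int\chi(s)\kappa_s\,ds$ is a Schwartz function. Hence
\[
\dot X_g(\chi)=\Theta\Big(g\int\chi(s)\kappa_s\,ds\Big)
\]
defines a distribution on $\R$ which depends continuously on $g\in\Gamma\backslash G$. We give $\Gamma\backslash G$ its Haar probability measure.

\begin{theorem}\label{models}
Let $H\in\{\frac14,\frac12,\frac34\}$. For almost every $g$ the distribution $\dot X_g$ is the derivative of a continuous function $X_g$ with $X_g(0)=0$. This defines a proper $H$-process $X^H$ in $\C$. It is M\"obius invariant for $H=\frac14,\frac34$ and Galilean invariant for $H=\frac12$.
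\end{theorem}

\begin{proof}
For $H=\frac12$ we have
\begin{equation}\label{rule1}
\begin{aligned}
N(0,x)\kappa_s&=\kappa_{s+x},& A(r)\kappa_s&=r^{1-H}\kappa_{rs},\\
B(a)\kappa_s&=e(-as)\kappa_s,& V(a)\kappa_s&=e(-as^2/4)\kappa_s.
\end{aligned}
\end{equation}
For $H=\frac14,\frac34$ we have
\begin{equation}\label{rule2}
\begin{gathered}
N(t,0)\kappa_s=\kappa_{s+t},\qquad A(\sqrt r)\kappa_s=r^{1-H}\kappa_{rs},\\
V(a)\kappa_s=\psi_a'(s)^{1-H}\kappa_{\psi_a(s)}\quad\text{if }1+as>0.
\end{gathered}
\end{equation}
The last identity holds for $H=\frac34$ because $e(sy^2)$ has Fourier transform $(-2is)^{-1/2}e(-\eta^2/4s)$. Differentiating in $y$ gives it for $H=\frac14$. All these are identities of tempered distributions and may be integrated against test functions in $s$.

A primitive of $\dot X_{N(t,x)B(a)}$ is
\begin{equation}\label{P}
P^H_{t,x,a}(s)=\sum_{n\in\Z}c(n)e(tn^2+xn)\int_0^s\kappa^H_\sigma(n-a)\,d\sigma,
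\end{equation}
summed over dyadic blocks in $|n|$. Put $P=P^H_{t,x,a}$ if $H=\frac14$ and $P=P^H_{t,x,0}$ otherwise. By Lemma \ref{sums}, the series for $P$ converges uniformly on $[-1,1]$ for almost all values of the parameters. The products
\begin{equation}\label{coord}
g=N(t,x)B(a)e(b)A(\lambda)V(a')
\end{equation}
give local coordinates on an open subset of $G$. By \eqref{rule1} and \eqref{rule2}, for almost every such $g$ the distribution $\dot X_g$ has near $0$ the primitive
\begin{equation}\label{transfer}
X_g(s)=\int_0^s\rho\,d(P\circ\psi).
\end{equation}
Here $\rho$ is a smooth complex function without zeros, and $\psi$ is smooth with $\psi(0)=0$ and $\psi'>0$.

For $\lambda\ne1$, conjugation by $A(\lambda)$ or by its inverse contracts each of $N(t,x)$, $B(a)$ and $V(a)$ to the identity. By Mautner's lemma an $A(\lambda)$-invariant function in $L^2(\Gamma\backslash G)$ is invariant under these elements, hence constant. Thus $A(\lambda)$ acts ergodically.

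Let $\mathcal E_r$ be the set of $g$ for which $\dot X_g$ has a continuous primitive on $(-r,r)$. This set and the primitive are Borel by the Lusin--Souslin theorem. By scaling, all $\mathcal E_r$ have the same measure. They increase as $r\downarrow0$, and their union is $A(\lambda)$-invariant and has positive measure by \eqref{transfer}. So every $\mathcal E_r$ has full measure, and $X_g$ is defined on $\R$ for almost every $g$.

By the first lines of \eqref{rule1} and \eqref{rule2}, each $Z_{t,r}$ is induced by a right translation of $\Gamma\backslash G$, and $Z_{0,r}$ is induced by $A(r)$ or $A(\sqrt r)$. Hence $X^H$ is an $H$-process. The second lines give, respectively,
\[
X_{ge(b)B(-a)}(t)=\int_0^te(as+b)\,dX_g(s),\qquad \int_0^t(\psi_a')^H\,dX_{gV(a)}=X_g(\psi_a(t)).
\]
These prove the asserted invariance.

Finally, suppose that $\re(zX^H(1))=0$ almost surely for some $z\ne0$. Then $\re(z\dot X_g)=0$ for almost all $g$, and by continuity for all $g$. Take $g=N(t,x)$. Then $\dot X_g(s)$ is a Fourier series in $(t,x,s)$ whose frequencies in $t$ are nonnegative and not all zero. No nonzero multiple of such a series has vanishing real part. So $X^H$ is proper.
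\end{proof}

\section{Entropy and essential values}

The aim of this section is the following estimate for the time spent in a small ball. It takes the place of a density bound.

\begin{prop}\label{sojourn}
Let $X$ be a proper $H$-process in $\R^m$ which is M\"obius or Galilean invariant. Let $L:\R^m\to\R^k$ be linear and onto, and put $Y=LX$ and $h=\min\{1,kH\}$. Then for all $K,\varepsilon>0$
\begin{equation}\label{SB}
\lim_{\ell\to\infty}\PP\Big(\Leb\big\{s\in[-1,1]:|Y(s)|\le K2^{-H\ell}\big\}\ge2^{-(h-\varepsilon)\ell}\Big)=0.
\end{equation}
\end{prop}

We keep these hypotheses throughout the section. Note that $Y$ is an $H$-process. Constants $C$ depend only on $k$ and $H$.

Let $\tau$ be uniform on $[0,1)$ and independent of all processes. Let $\langle\tau\rangle_j$ be the dyadic interval of length $2^{-j}$ containing $\tau$. For a continuous vector valued function $f$, let $[f]_n$ be the dyadic cube of side $2^{-\lfloor Hn\rfloor}$ containing $f(\tau)$. We write $\Ent$ for Shannon entropy in base $2$. It is always computed with respect to $\tau$ for a fixed path, and $\EE$ then averages over the path. If each atom of one partition meets at most $M$ atoms of another, the conditional entropy of the second given the first is at most $\log_2M$. We use this without comment.

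Put $h_n=\EE\Ent([Y]_n\mid[Y]_0)$, so that $0\le h_n\le kHn$. Rescaling each dyadic interval of length $2^{-j}$ to $[0,1)$ gives
\begin{equation}\label{super}
h_{j+\ell}-h_j\ge\EE\Ent\big([Y]_{j+\ell}\mid[Y]_j,\langle\tau\rangle_j\big)\ge h_\ell-C.
\end{equation}
Hence $h_\infty=\lim h_n/n$ exists. The main task is to prove $h_\infty\ge h$.

Equip $\Omega_k\times\R^k$ with the product of the law of $Y$ and Lebesgue measure. This measure is preserved by the flow
\[
T_t(\omega,y)=\big(Z_{t,1}\omega,\;y+\omega(t)\big).
\]
The sets which are invariant modulo null sets under each $T_t$ form a $\sigma$-field. By separability it is generated, modulo null sets, by a single Borel function $\phi$ with values in $[0,1]$.

Regard $\Phi(\omega)=\phi(\omega,\cdot)$ as an element of $L^1_{\rm loc}(\R^k)$. The translations $\mathsf t_v\varphi=\varphi(\cdot-v)$ act jointly continuously on this space. Invariance of $\phi$ and self-similarity give, for each $t$ and $r$,
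\begin{equation}\label{equiv}
\Phi(Z_{t,r}Y)=\mathsf t_{r^{-H}Y(t)}\,\Phi(Z_{0,r}Y)\quad\text{almost surely.}
\end{equation}
Let $S(\omega)=\{v:\mathsf t_v\Phi(\omega)=\Phi(\omega)\}$. This is a closed subgroup of $\R^k$. Since stabilizers vary upper semicontinuously, it is a Borel function of $\omega$ for the Fell topology.

\begin{lemma}\label{periods}
The group $S(Y)$ almost surely equals a fixed linear subspace $S$. If $S=\R^k$, then $h_\infty=kH$.
\end{lemma}

\begin{proof}
The invertible nonsingular map $\Sigma_r(\omega,y)=(Z_{0,r}\omega,r^{-H}y)$ satisfies $\Sigma_rT_{rt}=T_t\Sigma_r$. So $\phi\circ\Sigma_r$ also generates the invariant $\sigma$-field, and each of $\phi$ and $\phi\circ\Sigma_r$ is almost everywhere a Borel function of the other. Therefore $S(Z_{0,r}Y)=r^{-H}S(Y)$ almost surely. As $r\to0$, the right side converges to the identity component of $S(Y)$ while its law stays fixed. Hence $S(Y)$ is a linear subspace. It is then invariant under $Z_{0,r}$, and so it is constant.

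Now let $S=\R^k$. Then no bounded invariant function depends on $y$. Any $f\in L^1(\R^k)$ with $\int f=0$, viewed as a function of $(\omega,y)$, is thus annihilated by all bounded invariant functions. By the Hahn--Banach theorem it lies in the closed span of the functions $g-g\circ T_t$ with $g\in L^1$. Consequently $2^{-n}\int_0^{2^n}f\circ T_t\,dt\to0$ in $L^1$. By self-similarity this says that
\begin{equation}\label{mean}
\EE\int_{\R^k}\Big|\int_0^1f\big(y+2^{Hn}Y(t)\big)\,dt\Big|\,dy\longrightarrow0.
\end{equation}

Let $U,U'$ be independent and uniform on $[0,1)^k$, and put $\zeta_n=2^{Hn}Y(\tau)+U$. Apply \eqref{mean} to differences of indicators of unit cubes. It shows that, for every $v$, the laws of $\zeta_n$ and $\zeta_n+v$ given the path have expected total variation distance tending to zero. By dominated convergence the same holds for $\zeta_n$ and $\zeta_n+2^{H\ell}U'$, for each fixed $\ell$.

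For a random vector $\zeta$ let $\Lambda(\zeta)$ be the conditional entropy of $\lfloor\zeta\rfloor$ given $\lfloor2^{-H\ell}\zeta\rfloor$. This lies in $[0,kH\ell+C]$. Two laws at distance $\delta$ have a common part of mass $1-\delta$, so their values of $\Lambda$ differ by at most $1+\delta(kH\ell+C)$. Conditioning on $\zeta_n$ shows that $\Lambda(\zeta_n+2^{H\ell}U')\ge kH\ell-C$. Also $\Lambda(\zeta_n)\le\Ent([Y]_n\mid[Y]_{n-\ell})+C$. Hence
\[
\liminf_{n\to\infty}(h_n-h_{n-\ell})\ge kH\ell-C.
\]
This gives $h_\infty\ge kH-C/\ell$ for every $\ell$.
\end{proof}

Let $p$ be the orthogonal projection onto $S^\perp$. For a symmetry $(\rho,\psi)$ of $X$ put
\[
Y^\rho(t)=pL\int_0^t\rho\,dX,\qquad t\in[0,1].
\]
The next lemma says that $Y(\tau)$ nearly determines $Y^\rho(\tau)$.

\begin{lemma}\label{copies}
For every $\varepsilon>0$ there is $\eta>0$ such that every symmetry of size less than $\eta$ satisfies
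\[
\limsup_{n\to\infty}\frac1n\,\EE\Ent\big([Y^\rho]_n\mid[Y^\rho]_0,[Y]_n\big)\le\varepsilon.
\]
\end{lemma}

\begin{proof}
Fix $\ell\ge1$. By Lusin's theorem there is a compact set $\mathcal K\subset\Omega_k$ with $\PP(Y\in\mathcal K)\ge1-1/\ell$ on which $\Phi$ is continuous and $S(\omega)=S$. We claim that some $\delta>0$ has the following property. Suppose that $\alpha,\beta,\alpha',\beta'\in\mathcal K$ and $v,v'\in\R^k$ satisfy
\begin{gather*}
\mathsf d(\alpha,\alpha')\le\delta,\qquad \mathsf d(\beta,\beta')\le\delta,\qquad |pv|,|pv'|\le2\sqrt k,\\
\Phi(\beta)=\mathsf t_v\Phi(\alpha),\qquad \Phi(\beta')=\mathsf t_{v'}\Phi(\alpha').
\end{gather*}
Then
\begin{equation}\label{four}
|pv-pv'|\le2^{-H\ell}.
\end{equation}
Indeed, we may replace $v,v'$ by $pv,pv'$. If no $\delta$ worked, compactness would yield $\alpha,\beta\in\mathcal K$ and distinct $v,v'\in S^\perp$ with $\mathsf t_v\Phi(\alpha)=\Phi(\beta)=\mathsf t_{v'}\Phi(\alpha)$. This contradicts $S(\alpha)=S$.

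Let $(\rho,\psi)$ be a symmetry. By \eqref{sym}, an extension of the probability space carries a process $X'$ with the law of $X$ such that $X'(\psi(t))=\int_0^t\rho\,dX$ on $[0,1]$. Put $Y'=LX'$, so that $Y^\rho=pY'\circ\psi$. Call $t\in(0,1)$ \emph{$j$-good} if the following hold with $r=2^{-j}$:
\begin{itemize}
\item $Z_{t,r}Y$ and $Z_{\psi(t),r}Y'$ belong to $\mathcal K$ and are at distance at most $\delta$;
\item identity \eqref{equiv} holds for $Y$ at $t$ and for $Y'$ at $\psi(t)$.
\end{itemize}

Fix $t$ and write $\omega=Z_{t,r}X$. For $s$ in a bounded set and small $r$,
\[
Z_{\psi(t),r}X'(s)=\int_0^{\chi_r(s)}\rho(t+r\sigma)\,d\omega(\sigma),\qquad \chi_r(s)=\frac{\psi^{-1}(\psi(t)+rs)-t}r.
\]
Here $\omega$ has the law of $X$ for every $r$, and $\chi_r(s)\to s/\psi'(t)$ locally uniformly. So, as $r\to0$, the distance $\mathsf d(Z_{\psi(t),r}Y',Z_{t,r}Y)$ converges in law to
\[
\mathsf d\big(L\rho(t)X(\cdot/\psi'(t)),\,LX\big).
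\]
By continuity of the paths we can choose $\eta$, independent of $t$, such that this exceeds $\delta/2$ with probability at most $1/\ell$ whenever the size is less than $\eta$. For such a symmetry, Fubini's theorem and Fatou's lemma give
\[
\PP(\tau\text{ is not $j$-good})\le4/\ell\quad\text{for all large }j.
\]

Let $t,t'$ be $j$-good points with the same cubes $[Y]_{j+\ell}$ and the same cubes $[Y^\rho]_j$. By \eqref{equiv} we may apply \eqref{four} to the four rescaled paths at $t,t',\psi(t),\psi(t')$, with
\[
v=2^{Hj}\big(Y(t')-Y(t)\big),\qquad v'=2^{Hj}\big(Y'(\psi(t'))-Y'(\psi(t))\big).
\]
Since $|v|\le2\sqrt k\,2^{-H\ell}$, we obtain $|Y^\rho(t')-Y^\rho(t)|\le C2^{-H(j+\ell)}$. Thus on the good set the cubes $[Y]_{j+\ell}$ and $[Y^\rho]_j$ leave at most $C$ possibilities for $[Y^\rho]_{j+\ell}$. On its complement they leave at most $2^{k(H\ell+1)}$. Revealing whether $\tau$ is good costs at most one bit. Hence, for large $j$,
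\[
\EE\Ent\big([Y^\rho]_{j+\ell}\mid[Y^\rho]_j,[Y]_{j+\ell}\big)\le C.
\]
By the chain rule, the upper limit in the statement is at most $C/\ell$. It remains to choose $\ell\ge C/\varepsilon$.
\end{proof}

We next show that sufficiently many integrals of a path determine the time. Call a smooth map $g:[0,1]\to\R^{N'}$ \emph{$N$-nondegenerate} if $g(t),g'(t),\dots,g^{(N-1)}(t)$ are linearly independent for every $t$.

\begin{lemma}\label{separate}
Let $\xi$ be a proper real $H$-process and $\varepsilon>0$. There are integers $N$ and $M\ge2$ such that, for every $N$-nondegenerate $g$, the curve $\gamma(t)=\int_0^tg\,d\xi$ satisfies
\[
\limsup_{j\to\infty}\frac1j\,\EE\Ent\big(\langle\tau\rangle_j\mid[\gamma]_{Mj}\big)\le\varepsilon.
\]
\end{lemma}

\begin{proof}
Fix $\ell\ge2/\varepsilon$. By \eqref{nonconst} there is a compact set $\mathcal K\subset\Omega_1$ with $\PP(\xi\in\mathcal K)\ge1-1/\ell$ whose elements are constant on no interval. If all moments $\int_s^{s'}\sigma^\nu\,d\omega(\sigma)$, $\nu\ge0$, vanish, then integration by parts shows that $\omega-\omega(s)$ is orthogonal to all polynomials on $[s,s']$. In that case $\omega$ is constant there. By compactness there are therefore $N$ and $c_1>0$ such that
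\[
\max_{\nu<N}\Big|\int_s^{s'}\sigma^\nu\,d\omega(\sigma)\Big|\ge c_1
\]
for all $\omega\in\mathcal K$ and all $s,s'\in[0,1]$ with $s'-s\ge2^{-\ell}$. Choose an integer $M>N/H$.

Let $g$ be $N$-nondegenerate, and let $[t,t+r)$ be a dyadic interval with $\omega=Z_{t,r}\xi\in\mathcal K$. The Taylor remainder of order $N$ of $\sigma\mapsto g(t+r\sigma)$ is $O(r^N)$ in $C^1[0,1]$. Hence
\[
\gamma(t+rs')-\gamma(t+rs)=r^H\sum_{\nu<N}\frac{r^\nu g^{(\nu)}(t)}{\nu!}\int_s^{s'}\sigma^\nu\,d\omega(\sigma)+O(r^{H+N}).
\]
If $s'-s\ge2^{-\ell}$, nondegeneracy shows that the main term has norm at least $c_2r^{H+N-1}$, where $c_2>0$ does not depend on $t,r,s,s',\omega$. So the increment has norm at least $r^N$ once $r$ is small.

Let $r=2^{-i}$ with $i_0\le i\le j$, where $i_0$ and $j$ are large. The cubes $[\gamma]_{Mj}$ have diameter less than $r^N$. On an interval as above, $[\gamma]_{Mj}$ therefore leaves at most two possibilities for $\langle\tau\rangle_{i+\ell}$. Each interval fails to be of this kind with probability at most $1/\ell$. Thus
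\[
\EE\Ent\big(\langle\tau\rangle_{i+\ell}\mid\langle\tau\rangle_i,[\gamma]_{Mj}\big)\le2,
\]
and the chain rule completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sojourn}]
We first record what the invariance provides.

\smallskip
$(*)$ \emph{For all $N$ and $\eta>0$ there are at most $4N$ symmetries $(\rho_i,\psi_i)$ of size less than $\eta$, and an $N$-nondegenerate map $g$, such that for each component $g_\mu$ the function $g_\mu I$ is a real linear combination of the $\rho_i$.}
\smallskip

To see this, take small distinct $a_1,\dots,a_N>0$. In the M\"obius case let $g_\mu(t)=(1+a_\mu t)^{-2H}$. Its $\nu$-th derivative equals $g_\mu(t)\big(a_\mu/(1+a_\mu t)\big)^\nu$ times a nonzero number depending only on $\nu$ and $H$. So $g$ is $N$-nondegenerate by Vandermonde's determinant. In the Galilean case use the multipliers $e(\pm a_\mu t)$ and $e(\pm a_\mu t+b)$ with a small $b\ne0$. Their real span contains $\cos2\pi a_\mu t$ and $\sin2\pi a_\mu t$, and these $2N$ functions form an $N$-nondegenerate map for the same reason.

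We now prove $h_\infty\ge h$. By Lemma \ref{periods} we may assume that $S^\perp$ contains a unit vector $w$. The process $\xi=\langle w,Y\rangle$ is proper because $L$ is onto. Fix $\varepsilon>0$. Choose $N$ and $M$ by Lemma \ref{separate}. Then choose $\eta$ by Lemma \ref{copies}, with $\varepsilon/(4NM)$ in place of $\varepsilon$. Finally choose $\rho_i$ and $g$ by $(*)$.

Each component of $\gamma=\int g\,d\xi$ is a fixed linear combination of the functions $\langle w,Y^{\rho_i}\rangle$. So the cubes $[Y^{\rho_i}]_n$ leave $O(1)$ possibilities for $[\gamma]_n$, uniformly in $n$ and in the path. Put $n=Mj$ and $\zeta=([Y^{\rho_i}]_0)_i$. Then
\begin{align*}
\Ent\big(\langle\tau\rangle_j\mid[Y]_n\big)\le{}&\min\{j,\Ent(\zeta)\}+\sum_i\Ent\big([Y^{\rho_i}]_n\mid[Y^{\rho_i}]_0,[Y]_n\big)\\
&+\Ent\big(\langle\tau\rangle_j\mid[\gamma]_n\big)+O(1).
\end{align*}
Since the paths are bounded, $\Ent(\zeta)$ is almost surely finite. The first term therefore has expectation $o(j)$ by dominated convergence, and
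\[
\EE\Ent\big(\langle\tau\rangle_j\mid[Y]_n\big)\le2\varepsilon j+o(j).
\]
In the same way $\EE\Ent(\langle\tau\rangle_j\mid[Y]_0)=j-o(j)$. By the chain rule,
\begin{align*}
\Ent\big([Y]_n\mid[Y]_0\big)={}&\Ent\big(\langle\tau\rangle_j\mid[Y]_0\big)-\Ent\big(\langle\tau\rangle_j\mid[Y]_n\big)\\
&+\Ent\big([Y]_n\mid[Y]_0,\langle\tau\rangle_j\big).
\end{align*}
The last term has expectation at least $h_{n-j}-C$ by \eqref{super}. Taking expectations, dividing by $j$ and letting $j\to\infty$, we get
\[
Mh_\infty\ge1-2\varepsilon+(M-1)h_\infty.
\]
Hence $h_\infty\ge1\ge h$.

It remains to deduce \eqref{SB}. Let $\mu$ be the law of $Y(\tau)$ given the path, and put
\[
\iota_\ell=-\log_2\big(\mu([Y]_\ell)/\mu([Y]_0)\big).
\]
Then $\EE\iota_\ell=h_\ell$. Counting subcubes gives $\PP(\iota_\ell>kH\ell+x)\le2^{-x}$ for $x>0$. Next consider the dyadic intervals of length $2^{-\ell}$ on which $Y$ oscillates by at most $K2^{-H\ell}$. Their images meet $O_K(2^\ell)$ cubes of level $\ell$. Consequently
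\[
\PP\big(\iota_\ell>(1+\varepsilon)\ell\big)\le\PP\big(\osc(Y,[0,1])>K\big)+O_K(2^{-\varepsilon\ell})
\]
for all $K$ and $\varepsilon$. The two bounds show that $(\iota_\ell/\ell-h)^+\to0$ in $L^1$. Since $h_\infty\ge h$, it follows that $\iota_\ell/\ell\to h$ in probability.

Let $B_\ell$ be the closed ball of radius $K2^{-H\ell}$ about $Y(\tau)$. It meets $O_K(1)$ cubes of level $\ell$, so summing over cubes gives $\EE[\mu(B_\ell)/\mu([Y]_\ell)]=O_K(1)$. Also $\mu([Y]_\ell)\le2^{-\iota_\ell}$. Therefore $\PP(\mu(B_\ell)\ge\frac14 2^{-(h-\varepsilon)\ell})\to0$. On the event $\tau\in[\frac14,\frac34]$, the process $Z_{\tau,1/4}Y$ has the law of $Y$, and the time it spends during $[-1,1]$ within distance $K2^{-H\ell}$ of the origin is at most $4\mu(B_\ell)$. This proves \eqref{SB}.
\end{proof}

\section{Tangent processes and Hausdorff dimension}

In this section $J$ denotes a compact interval of positive length, and $\Gr f(J)=\{(t,f(t)):t\in J\}$. Our main results are the following three theorems.

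\begin{theorem}\label{main}
Let $X$ be a proper $H$-process in $\R^m$ which is M\"obius or Galilean invariant. Almost surely the following holds for every $J$ and every $C^1$ map $F:\R\times\R^m\to\R^k$ whose derivative in the second variable is onto at some point of $\Gr X(J)$. The function $f(t)=F(t,X(t))$ satisfies
\begin{equation}\label{formula}
\begin{aligned}
\dimh f(J)&\ge\min\{k,\,1/H\},\\
\dimh\Gr f(J)&\ge\min\{1/H,\,1+k(1-H)\}.
\end{aligned}
\end{equation}
Both are equalities if $\EE\sup_{[0,1]}|X|^q<\infty$ for some $q>1/H$.
\end{theorem}

\begin{theorem}\label{thmR}
Let $R$ be given by \eqref{riemann}. For every $J$, every $z\in\C\setminus\{0\}$ and every $C^1$ function $g:\R\to\C$,
\begin{gather*}
\dimh\Gr\re(zR)(J)=\tfrac54,\\
\dimh(R+g)(J)=\dimh\Gr(R+g)(J)=\tfrac43.
\end{gather*}
\end{theorem}

\begin{theorem}\label{thmT}
Let $u_0:\R/\Z\to\C$ be piecewise $C^2$ and discontinuous, with all its jumps at rational points. Let $u$ be given by \eqref{talbot}, and let $v$ be one of $\re u$, $\im u$ and $|u|^2$. Then
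\begin{align*}
\dimh\Gr v(t,\cdot)([0,1])&=\tfrac32\quad\text{for almost every }t,\\
\dimh\Gr v(\cdot,x)([0,1])&=\tfrac74\quad\text{for almost every }x,\\
\dimh\Gr v([0,1]^2)&=\tfrac{11}4.
\end{align*}
For $v=u$ the three dimensions are $2$, $\frac52$ and $\frac72$.
\end{theorem}

\begin{remark}
The process $B\circ\beta$ from the Introduction shows that the invariance hypothesis cannot be dropped from Theorem \ref{main}. In Theorem \ref{thmT}, rationality of the jumps provides the lattice $\Gamma$. It covers the square wave considered in \cite{Berry,BK}. We do not treat jumps at arbitrary positions.
\end{remark}

We begin with the upper bounds, which follow from a standard covering argument.

\begin{lemma}\label{upper}
Let $f:\R\to\R^k$ be continuous and $q>1/H$. Suppose that for all $J$ and $\varepsilon>0$
\begin{equation}\label{moment}
\int_J\sup_{|s|\le r}|f(t+s)-f(t)|^q\,dt=O(r^{q(H-\varepsilon)})\quad\text{as }r\to0.
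\end{equation}
Then the inequalities opposite to \eqref{formula} hold.
\end{lemma}

\begin{proof}
Let $I$ run through the dyadic intervals of length $r$ meeting $J$. By \eqref{moment} and H\"older's inequality,
\[
\sum_I\osc(f,I)^\theta=O(r^{\theta(H-\varepsilon)-1})\qquad\text{for }0<\theta\le q.
\]
The graph over $I$ has diameter at most $r+\osc(f,I)$. Taking $\theta>1/H$ shows that the graph, and hence the range, has dimension at most $1/H$. The graph over $I$ is also covered by $O((1+\osc(f,I)/r)^k)$ cubes of side $r$. If $k<1/H$, taking $\theta=k$ gives the bound $1+k(1-H)$. If $k\ge1/H$, this number is at least $1/H$.
\end{proof}

Condition \eqref{moment} clearly passes from $f$ to $F(\cdot,f(\cdot))$ for every $C^1$ map $F$.

For the lower bounds, we say that a continuous function $f$ is \emph{tangent at $t$} to an $H$-process $Y$ if, for every integer $\ell\ge1$, the empirical distributions of the sequence $(Z_{t,2^{-j\ell}}f)_{j\ge0}$ converge weakly to the law of $Y$. This depends only on $f$ near $t$. By Birkhoff's theorem, for each fixed $t$ almost every path of $Y$ is tangent to $Y$ at $t$.

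\begin{lemma}\label{stable}
Let $f$ be tangent to $Y$ at $t$.
\begin{enumerate}
\item If $g$ is continuous and $g(t+s)-g(t)=o(|s|^H)$, then $f+g$ is tangent to $Y$ at $t$.
\item If $F=F(t,y)$ is $C^1$, then $F(\cdot,f(\cdot))$ is tangent to $\partial_yF(t,f(t))Y$ at $t$. In particular, $\int\rho\,df$ is tangent to $\rho(t)Y$.
\item If $\psi$ is $C^1$, $\psi(t_0)=t$ and $\psi'(t_0)>0$, then $f\circ\psi$ is tangent to $\psi'(t_0)^HY$ at $t_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case the rescaling of the new function has the form $\Psi_r(Z_{t,r}f)$. As $r\to0$, the maps $\Psi_r$ converge uniformly on compact sets of paths. The limits are the continuous maps sending $\omega$ to $\omega$, to $\partial_yF(t,f(t))\omega$ and to $\omega(\psi'(t_0)\,\cdot)$, respectively. The empirical distributions are tight because they converge, and the assertions follow.
\end{proof}

\begin{lemma}\label{lower}
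Let $f:\R\to\R^k$ be continuous and $h=\min\{1,kH\}$. Suppose that at each point of a subset of $J$ of positive measure, $f$ is tangent to some $H$-process satisfying \eqref{SB}. Then \eqref{formula} holds.
\end{lemma}

\begin{proof}
Fix $0<\varepsilon<h$. For integers $K\ge1$ and $\ell\ge1/\varepsilon$ let $\mathcal G_{K,\ell}$ be the set of $\omega\in\Omega_k$ such that
\begin{gather*}
\sup_{|s|\le2^{-\ell}}|\omega(s)|<K2^{-H\ell},\\
\Leb\{s\in[-1,1]:|\omega(s)|\le3K2^{-H\ell}\}<2^{-(h-\varepsilon)\ell}.
\end{gather*}
This set is open. An $H$-process satisfying \eqref{SB} belongs to it with probability greater than $1-\varepsilon$ if first $K$ and then $\ell$ is chosen large. There are only countably many choices of these integers. By the portmanteau theorem we therefore find $K,\ell,j_0$ and a Borel set $A\subset J$ of positive measure with the following property. For $t\in A$ and $j\ge j_0$, all but at most $\varepsilon j$ of the indices $0\le i<j$ satisfy $Z_{t,2^{-i\ell}}f\in\mathcal G_{K,\ell}$. We call these indices good for $t$.

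Fix $j\ge j_0$, $0\le i_0\le j$, a dyadic interval $I_0$ of length $2^{-i_0\ell}$ and $y\in\R^k$. Put $\delta=2^{-Hj\ell}$ and
\[
B=\{t\in A\cap I_0:|f(t)-y|\le\delta\}.
\]
For $\Lambda\subset\{i_0,\dots,j-1\}$ let $B_\Lambda$ be the set of points of $B$ for which all $i\in\Lambda$ are good.

Let $i\in\Lambda$, and let $I$ be a dyadic interval of length $2^{-i\ell}$ containing a point $t\in B_\Lambda$. Suppose that a dyadic subinterval $I'$ of length $2^{-(i+1)\ell}$ contains a point $t'\in B_\Lambda$. The first condition at $t'$ gives
\[
|f(s)-f(t)|\le K2^{-H(i+1)\ell}+2\delta\le3K2^{-H(i+1)\ell}\qquad\text{for all }s\in I'.
\]
By the second condition at $t$, these subintervals fill a proportion at most $2^{-(h-\varepsilon)\ell}$ of $I$. Hence $\Leb(B_\Lambda)\le2^{-i_0\ell-(h-\varepsilon)\ell\,\#\Lambda}$.

The set $B$ is covered by at most $2^j\le2^{\varepsilon j\ell}$ sets $B_\Lambda$ with $\#\Lambda\ge j-i_0-\varepsilon j$. Therefore
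\[
\Leb(B)\le2^{-i_0\ell-h(j-i_0)\ell+3\varepsilon j\ell}.
\]
Take $i_0=0$. Then the image of $\Leb|_A$ under $f$ gives mass $O(\delta^{(h-3\varepsilon)/H})$ to each ball of radius $\delta$. Now take $i_0=\lfloor Hj\rfloor$. An interval of length $2\delta$ meets at most three intervals $I_0$, so the lift of $\Leb|_A$ to the graph gives mass $O(\delta^{1+(h(1-H)-3\varepsilon)/H})$ to each ball of radius $\delta$. We apply the mass distribution principle and let $\varepsilon\to0$. This yields the lower bounds $h/H$ and $1+h(1-H)/H$, which are those of \eqref{formula}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Fubini's theorem, almost every path is tangent to $X$ at almost every $t$. Fix such a path and any $J$ and $F$ as in the statement. The linear map $L_t=\partial_yF(t,X(t))$ is onto for all $t$ in a subinterval of $J$. At almost every such $t$, the function $f$ is tangent to $L_tX$ by Lemma \ref{stable}. This process satisfies \eqref{SB} by Proposition \ref{sojourn}, so Lemma \ref{lower} gives \eqref{formula}.

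Under the moment assumption, the integral in \eqref{moment} for $X$ has expectation $O(r^{qH})$. By Markov's inequality and the Borel--Cantelli lemma along dyadic $r$, almost every path satisfies \eqref{moment}. Lemma \ref{upper} then gives equality.
\end{proof}

The link with the deterministic series is the following.

\begin{prop}\label{tangent}
Let $H\in\{\frac14,\frac12\}$. For almost every $(t,x)$, the function $P^H_{t,x,0}$ of \eqref{P} is tangent at $0$ to a nonzero complex multiple of $X^H$. The same holds for $P^{3/4}_{t,0,0}$ and $X^{3/4}$, for almost every $t$.
\end{prop}

\begin{proof}
By Theorem \ref{models}, $X_g$ is tangent to $X^H$ at $0$ for almost every $g$. This therefore holds for almost all values of the coordinates in \eqref{coord}. By \eqref{transfer} we have $P\circ\psi=\int\rho^{-1}\,dX_g$ near $0$. So Lemma \ref{stable} shows that $P$ is tangent at $0$ to a nonzero multiple of $X^H$. For $H=\frac12,\frac34$ this is the assertion.

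For $H=\frac14$ it is the assertion for $P^{1/4}_{t,x,a}$ and almost every $(t,x,a)$. By Lemma \ref{sums}(3) and the Borel--Cantelli lemma,
\[
P^{1/4}_{t,x,a}(s)-P^{1/4}_{t,x,0}(s)=o(|s|^{1/4})
\]
for almost every $(t,x,a)$. Lemma \ref{stable}(1) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmR}]
We have
\[
P^{3/4}_{t,0,0}(s)=s+\frac{R(t+s)-R(t)}{\pi i}.
\]
By Proposition \ref{tangent} and Lemma \ref{stable}, at almost every $t$ each of $R+g$ and $\re(zR)$ is tangent to $LX^{3/4}$ for some real linear map $L$ onto $\C$ or $\R$, respectively. Proposition \ref{sojourn} and Lemma \ref{lower} give \eqref{formula} with $H=\frac34$ and $k=2$ or $k=1$. By Lemma \ref{sums}(1), condition \eqref{moment} holds with $q=2>\frac43$. Lemma \ref{upper} gives equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmT}]
Let $u_0$ have jumps of size $c_\nu$ at the points $x_\nu$. Integrating by parts twice gives
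\[
\widehat{u_0}(n)=\frac{c(n)}{2\pi in}+O(n^{-2}),\qquad c(n)=\sum_\nu c_\nu e(-nx_\nu).
\]
The sequence $c$ is periodic and not identically zero. Write $u=u^*+u^{**}$, where
\[
u^*(t,x)=\sum_{n\ne0}\frac{c(n)}{2\pi in}\,e(n^2t+nx).
\]
The coefficients of $u^{**}$ are $O(n^{-2})$. So $u^{**}$ is uniformly H\"older continuous, of order $\frac12$ in $t$ and of every order less than $1$ in $x$. Moreover,
\begin{align*}
P^{1/2}_{t,x,0}(s)&=u^*(t,x+s)-u^*(t,x)+c(0)s,\\
P^{1/4}_{t,x,0}(s)&=u^*(t+s,x)-u^*(t,x).
\end{align*}

We apply Lemma \ref{sums}(2), Fubini's theorem and the Borel--Cantelli lemma. They show that $u(t,\cdot)$, for almost every $t$, and $u(\cdot,x)$, for almost every $x$, are continuous and satisfy \eqref{moment} with $q=6$. The exponents are $H=\frac12$ and $H=\frac14$, respectively. By Proposition \ref{tangent} and Lemma \ref{stable}, almost all of these sections are also tangent almost everywhere to nonzero multiples of $X^H$. In particular, they are nonzero on some subinterval of $[0,1]$.

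The maps sending $z$ to $\re z$, $\im z$, $|z|^2$ and $z$ all have surjective derivative on $\C\setminus\{0\}$. Proposition \ref{sojourn} and Lemmas \ref{upper}--\ref{lower} therefore give equality in \eqref{formula} for the sections of $v$, with $k=1$ for real $v$ and $k=2$ for $v=u$. The graphs thus have dimension $1+\frac k2$ in space and $1+\frac{3k}4$ in time.

It remains to treat the whole graph. Its sections at almost every $x$ have dimension $1+\frac{3k}4$. By the slicing inequality \cite[Theorem 7.7]{Mattila}, a set whose parallel hyperplane sections have dimension at least $s>0$, for a set of hyperplanes of positive measure, has dimension at least $s+1$. Hence $\dimh\Gr v([0,1]^2)\ge2+\frac{3k}4$.

For the opposite inequality let $\mathcal D_K$ be the set of times defined before Lemma \ref{carpet}. On $\mathcal D_K\times[0,1]$ the function $u$ is bounded, so $v$ is a Lipschitz function of $u$ there. By Lemma \ref{carpet}, the graph of $v$ over this set is covered by $O(r^{-2-3k/4-k\varepsilon})$ cubes of side $r$. The times in $[0,1]$ belonging to no $\mathcal D_K$ are rational or Liouville numbers, and they form a set of Hausdorff dimension zero. The graph over these times lies in the product of that set with $\R^{1+k}$. So it has dimension at most $1+k<2+\frac{3k}4$. This completes the proof.
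\end{proof}

\appendix
\section{}

We use Bourgain's estimate \cite{Bourgain}: for every $\varepsilon>0$,
\begin{equation}\label{strich}
\Big\|\sum_{|n|\le N}b_n\,e(tn^2+xn)\Big\|_{L^6([0,1]^2)}\le C_\varepsilon N^\varepsilon\Big(\sum|b_n|^2\Big)^{1/2}.
\end{equation}
Below, $N$ runs through powers of two, and the block of order $N$ of a series is its part with $N\le|n|<2N$. Constants do not depend on $r$ or $N$.

\begin{lemma}\label{sums}
Let $\varepsilon>0$ and $a\in\R$, and write $|f|_r=\sup_{|s|\le r}|f(s)|$. For $0<r\le1$ the following hold.
\begin{enumerate}
\item The norm of $|P^{3/4}_{t,0,0}|_r$ in $L^2([0,1],dt)$ is $O(r^{3/4})$.
\item For $H\in\{\frac14,\frac12\}$, the norm of $|P^H_{t,x,0}|_r$ in $L^6([0,1]^2,dt\,dx)$ is $O(r^{H-\varepsilon})$.
\item The norm of $|P^{1/4}_{t,x,a}-P^{1/4}_{t,x,0}|_r$ in $L^6([0,1]^2,dt\,dx)$ is $O(r^{1/3-\varepsilon})$.
\end{enumerate}
In each case the bound holds for the sum of the norms of the blocks. Hence the series converge uniformly on $[-1,1]$ for almost all parameters.
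\end{lemma}

\begin{proof}
The terms with $n=0$ are $O(r)$. Each block has the form
\[
Q(s)=\sum_{N\le|n|<2N}b_n(s)c(n)e(tn^2+xn),\qquad b_n(0)=0.
\]
Suppose that $|b_n|=O(\alpha)$ and $|b_n'|=O(\beta)$ on $[-r,r]$. Since $|Q|_r^q\le q\int_{-r}^r|Q|^{q-1}|Q'|\,ds$, H\"older's inequality and \eqref{strich} give, for $q=6$,
\begin{equation}\label{block}
\big\||Q|_r\big\|_{L^q}=O\big(N^{1/2+\varepsilon}\alpha^{1-1/q}(r\beta)^{1/q}\big).
\end{equation}
For $x=0$ and $q=2$, Parseval's identity gives the same bound with $\varepsilon=0$. We may take the following values.
\[
\begin{array}{l|c|c|c}
&\alpha&\beta&N_*\\ \hline
(1)&\min\{r,N^{-2}\}&1&r^{-1/2}\\
(2),\ H=1/2&\min\{r,N^{-1}\}&1&r^{-1}\\
(2),\ H=1/4&\min\{rN,N^{-1}\}&N&r^{-1/2}\\
(3)&\min\{r,N^{-1}\}&N&r^{-1}
\end{array}
\]
For the last row, note that
\[
\int_0^s y\,e(\sigma y^2)\,d\sigma=\frac{e(sy^2)-1}{2\pi iy}
\]
is $O(1/(1+|y|))$ for $|s|\le1$, and that its derivative in $y$ is at most $3|s|$ in modulus. In each row, for small $\varepsilon$, the bound \eqref{block} increases geometrically for $N\le N_*$ and decreases geometrically afterwards. Apart from the factor $N^\varepsilon$, its values at $N_*$ are $r^{3/4}$, $r^{1/2}$, $r^{1/4}$ and $r^{1/3}$. Summing over $N$ proves the lemma.
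\end{proof}

For an integer $K\ge2$ let $\mathcal D_K$ be the set of $t\in[0,1]$ such that $|t-p/q|\ge K^{-1}q^{-K}$ for all integers $p$ and $q\ge1$.

\begin{lemma}\label{carpet}
The function $u$ of Theorem \ref{thmT} is bounded on $\mathcal D_K\times\R$. For $k\in\{1,2\}$ and $\varepsilon>0$,
\[
\sum_I\osc\big(u,\,I\cap(\mathcal D_K\times\R)\big)^k=O\big(r^{-2+k(1/4-\varepsilon)}\big),
\]
where $I$ runs through the dyadic squares of side $r$ in $[0,1]^2$.
\end{lemma}

\begin{proof}
Since $u^{**}$ is H\"older continuous of order $\frac12$, it suffices to treat $u^*$. Let $u_N$ denote its blocks, and let $t\in\mathcal D_K$. Dirichlet's theorem gives coprime $p,q$ with $q\le N$ and $|t-p/q|\le1/(qN)$. Then $q^{K-1}\ge N/K$. By Weyl's inequality \cite[Lemma 2.4]{Vaughan}, any sum of $e(tn^2+xn)$ over at most $N$ consecutive integers is
\[
O\big(N^{1+\varepsilon}(q^{-1}+N^{-1}+qN^{-2})^{1/2}\big)=O(N^{1-\delta})
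\]
uniformly in $x$, for small $\varepsilon$ and some $\delta=\delta(K)>0$. The sequence $c$ is a finite combination of characters, so partial summation gives $u_N=O(N^{-\delta})$ on $\mathcal D_K\times\R$. This proves boundedness. It also shows that the blocks with $N>r^{-1/\delta}$ contribute $O(r)$ to each oscillation.

Let $Q$ be a trigonometric polynomial of degree $O(N^2)$ in $t$ and $O(N)$ in $x$. By Taylor expansion and Bernstein's inequality, its supremum over the rectangle with sides $N^{-2}$ and $N^{-1}$ centred at $(t,x)$ has $L^6$ norm $O(\|Q\|_6)$. Covering a square by such rectangles gives
\[
\Big\|\sup_{|s|,|\sigma|\le r}|Q(t+s,x+\sigma)|\Big\|_6=O\big((1+N^2r)^{1/6}(1+Nr)^{1/6}\|Q\|_6\big).
\]
For $N\le r^{-1/2}$ apply this and \eqref{strich} to $\nabla u_N$. The oscillation of $u_N$ over the square of side $2r$ centred at $(t,x)$ then has $L^6$ norm $O(rN^{3/2+\varepsilon})$. For $N>r^{-1/2}$ apply them to $u_N$, which gives $O\big(N^\varepsilon(N^{-1/6}r^{1/6}+r^{1/3})\big)$. Both bounds are $O(N^\varepsilon r^{1/4})$. Now sum over $N\le r^{-1/\delta}$, rename $\varepsilon$, and use H\"older's inequality.
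\end{proof}

\begin{thebibliography}{99}
\bibitem{Berry} M. V. Berry, Quantum fractals in boxes, \emph{J. Phys. A} 29 (1996), 6617--6629.
\bibitem{BK} M. V. Berry and S. Klein, Integer, fractional and fractal Talbot effects, \emph{J. Modern Opt.} 43 (1996), 2139--2164.
\bibitem{Bourgain} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, \emph{Geom. Funct. Anal.} 3 (1993), 107--156.
\bibitem{CM} F. Cellarosi and J. Marklof, Quadratic Weyl sums, automorphic functions and invariance principles, \emph{Proc. Lond. Math. Soc.} 113 (2016), 775--828.
\bibitem{CC} F. Chamizo and A. C\'ordoba, Differentiability and dimension of some fractal Fourier series, \emph{Adv. Math.} 142 (1999), 335--354.
\bibitem{CET} V. Chousionis, M. B. Erdo\u gan and N. Tzirakis, Fractal solutions of linear and nonlinear dispersive partial differential equations, \emph{Proc. Lond. Math. Soc.} 110 (2015), 543--564.
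\bibitem{HV} F. de la Hoz and L. Vega, Vortex filament equation for a regular polygon, \emph{Nonlinearity} 27 (2014), 3031--3057.
\bibitem{Duis} J. J. Duistermaat, Selfsimilarity of ``Riemann's nondifferentiable function'', \emph{Nieuw Arch. Wisk.} 9 (1991), 303--337.
\bibitem{Ece} D. Eceizabarrena, On the Hausdorff dimension of Riemann's non-differentiable function, \emph{Trans. Amer. Math. Soc.} 374 (2021), 7679--7713.
\bibitem{ES} M. B. Erdo\u gan and G. Shakan, Fractal solutions of dispersive partial differential equations on the torus, \emph{Selecta Math.} 25 (2019).
\bibitem{HS} M. Hochman and P. Shmerkin, Local entropy averages and projections of fractal measures, \emph{Ann. of Math.} 175 (2012), 1001--1059.
\bibitem{Jaffard} S. Jaffard, The spectrum of singularities of Riemann's function, \emph{Rev. Mat. Iberoamericana} 12 (1996), 441--460.
\bibitem{KS} P. Kern and E. S\"onmez, On the carrying dimension of occupation measures for self-affine random fields, arXiv:1705.05676.
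\bibitem{LLZ} C.-K. Lai, K.-S. Lau and P.-F. Zhang, Hausdorff dimension of images and graphs of some random complex series, arXiv:2603.05986.
\bibitem{LiXiao} Y. Li and Y. Xiao, Multivariate operator-self-similar random fields, \emph{Stochastic Process. Appl.} 121 (2011), 1178--1200.
\bibitem{LV} G. Lion and M. Vergne, \emph{The Weil Representation, Maslov Index and Theta Series}, Birkh\"auser, 1980.
\bibitem{Mattila} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge Univ. Press, 1995.
\bibitem{Osk} K. I. Oskolkov, A class of I. M. Vinogradov's series and its applications in harmonic analysis, in \emph{Progress in Approximation Theory}, Springer, 1992, 353--402.
\bibitem{Ratner} M. Ratner, Horocycle flows, joinings and rigidity of products, \emph{Ann. of Math.} 118 (1983), 277--313.
\bibitem{RS} H. Ren and W. Shen, A dichotomy for the Weierstrass-type functions, \emph{Invent. Math.} 226 (2021), 1057--1100.
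\bibitem{Rod} I. Rodnianski, Fractal solutions of the Schr\"odinger equation, \emph{Contemp. Math.} 255 (2000), 181--187.
\bibitem{Schmidt} K. Schmidt, \emph{Cocycles on Ergodic Transformation Groups}, Macmillan, Delhi, 1977.
\bibitem{Shen} W. Shen, Hausdorff dimension of the graphs of the classical Weierstrass functions, \emph{Math. Z.} 289 (2018), 223--266.
\bibitem{Sonmez} E. S\"onmez, The Hausdorff dimension of multivariate operator-self-similar Gaussian random fields, arXiv:1511.09311.
\bibitem{Sonmez2} E. S\"onmez, Fractal behavior of multivariate operator-self-similar stable random fields, arXiv:1602.01282.
\bibitem{Vaughan} R. C. Vaughan, \emph{The Hardy--Littlewood Method}, 2nd ed., Cambridge Univ. Press, 1997.
\bibitem{Wu} M. Wu, Projection theorems with countably many exceptions and applications to the exact overlaps conjecture, preprint, 2025.
\bibitem{W1} \emph{Hausdorff dimension of graphs of Weierstrass-type functions}, preprint, arXiv:2612.15169.
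\bibitem{W2} \emph{Dimensions of graphs of Weierstrass-type functions}, preprint, arXiv:2612.29301.
\end{thebibliography}

\end{document}
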